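\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\La}{\Lambda}

\begin{document}

\title[Unirational subvarieties of $\sA_g$]{Frobenius Slopes and Unirational Subvarieties of $\sA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $Z$ is a subvariety of codimension at most $g-13$ in the moduli space $\sA_g$ of principally polarized complex abelian varieties, then by a theorem of Weissauer $Z$ is of general type, hence not unirational. In characteristic $p>0$, differential forms do not obstruct unirationality. We show that there is nevertheless a constant $c(p)$ such that, in characteristic $p$, no subvariety of $\sA_g$ of codimension at most $g-c(p)$ is unirational (Theorem \ref{main}). This holds for every prime $p$, with no assumption on singularities, $p$-rank or separability. The obstruction is a piece of crystalline cohomology of large slope, which we obtain from theta series (Proposition \ref{slope}).
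\end{abstract}
\maketitle

\section{Introduction}
If $g$ is large, the coarse moduli space $\sA_g$ of principally polarized abelian varieties over $\C$ is not unirational, by work of Freitag, Tai and Mumford (see \cite{Mu2}). Weissauer \cite{We2} proved much more: for $g\ge 13$, every subvariety of codimension at most $g-13$ is of general type. Characteristic $0$ is needed to deduce that these subvarieties are not unirational, because an inseparable map can kill differential forms. Indeed, Shioda \cite{Sh} found unirational surfaces of general type in characteristic $p>0$. Moreover, a subvariety of $\sA_g$ in characteristic $p$ need not lift to characteristic $0$, and it need not meet the ordinary locus.

An obstruction which survives inseparable maps is given by the slopes of Frobenius (\cite{Ek}, \cite{Es}). The closest application to a moduli space is due to Sawin \cite{Sa}, who showed that $\overline{\mathcal M}_{1,n}$ is not uniruled in characteristic $p$ for $n\ge p\ge 11$. It rests on the existence of $p$-ordinary elliptic cusp forms of level one, and there are none for $p\le 7$.

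We settle the question whether Weissauer's non-unirationality statement has an analogue in characteristic $p$. The following theorem is proven in section \ref{sec4}.

\begin{thm}\label{main}
For every prime $p$ there is an integer $r>0$ with the following property. Let $k$ be an algebraically closed field of characteristic $p$, let $g\ge 2r$, and put $i=rg-r(r-1)/2$. If $Z\subset \sA_g\otimes k$ is an irreducible subvariety of codimension $<g-r$, then there is no dominant rational map $Y_0\times\P^s\dashrightarrow Z$ with $\dim Y_0<i$. In particular, $Z$ is not unirational.
\end{thm}

Thus one can take $c(p)=2r$. We do not compute $r$, and we do not prove that $Z$ is not uniruled.

To describe the method, fix $N\ge 3$ prime to $p$. Let $X$ be a smooth projective toroidal compactification over $\Z[1/N,\zeta_N]$ of the moduli space with symplectic level $N$ structure \cite{FC}. We choose it so that the boundary has strict normal crossings and $G={\rm Sp}_{2g}(\Z/N)$ acts. Put $K={\rm Frac}\,W(k)$ and
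\[
H=H^i_{\rm cris}(X_k/K)^G=H^i_{\rm dR}(X_K)^G .
\]

\begin{prop}\label{slope}
For every prime $p$ there is an integer $r\ge 7$ such that, for all $g\ge 2r$, the isocrystal $H$ has a slope $>i-1$.
\end{prop}

A cup product computation shows that a class of slope $>i-1$ survives on an alteration of any subvariety of codimension $<g-r$. On the other hand, Blickle and Esnault observed that for a singular projective variety with trivial $CH_0$, the cohomology which survives on an alteration has coniveau $1$ (\cite{BE}, Proposition 1.2). Classes of coniveau $1$ have slopes $\le i-1$, and the theorem follows.

\medskip
{\it Sources of the techniques:} The construction of holomorphic forms from theta series is due to Freitag and Weissauer (\cite{Fr}, \cite{We1}). Reading Frobenius off expansion coefficients is in the spirit of Katz \cite{Ka}. Cup products with invariant classes are used to study restriction maps in \cite{Ve}. In section \ref{sec3} we count modulo $p$ by fixed points of a $p$-group, as in \cite{TV}, and use the familiar fact that the Steinberg representation is ordinary. Proposition \ref{rare} is a Hermitian analogue of a theorem of Bannai \cite{Ba}.

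\section{Holomorphic forms}\label{sec2}
In this section $r\ge 7$ and $g\ge 2r$ are arbitrary. We set
\[
n=\frac{g(g+1)}2,\qquad n'=n-i=\frac{(g-r)(g-r+1)}2,\qquad \nu=g+1-r .
\]

\subsection{Characteristic 0}
On the Siegel space $\mathfrak H_g$ we identify $d\tau_{ab}$ with $e_ae_b\in{\rm Sym}^2\C^g$. If $U\subset\C^g$ has dimension $r$, then $U\cdot\C^g\subset{\rm Sym}^2\C^g$ has dimension $i$. Let $\omega_U$ generate its top exterior power. The $\omega_U$ span an irreducible representation $\rho\subset\bigwedge^i{\rm Sym}^2\C^g$ of ${\rm GL}_g$. Its highest weight is $(g+1,\dots,g+1,r,\dots,r)$, with $r$ entries equal to $g+1$. By Weissauer (\cite{We1}, see also \cite{vdG}), $H^0(X_\C,\Omega^i)^G$ is exactly the space of Siegel modular forms for ${\rm Sp}_{2g}(\Z)$ with values in $\rho$.

Consider the graded ring
\[
R=\Q[\lambda_1,\lambda_2,\dots]/\bigl((1+\lambda_1+\lambda_2+\cdots)(1-\lambda_1+\lambda_2-\cdots)-1\bigr).
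\]
The Chern classes of the Hodge bundle define maps $R^c\to H^{2c}(X)$. The cohomology ring of the Lagrangian Grassmannian $LG_h$ is $R/(\lambda_j:j>h)$, so it agrees with $R$ in degrees $c\le h$. Let $B^*\subset H^*(X)$ be the sum of the Gysin images of the boundary divisors. It is the kernel of the restriction to the interior.

\begin{prop}\label{cup}
Let $c<g-r$. In de Rham cohomology over any field containing $\Q(\zeta_N)$, the following hold.
\begin{itemize}
\item[(a)] Every class in $H^{2c}(X)^G$ is congruent modulo $B^{2c}$ to a linear combination of classes in $R^c$. One has $\lambda_1^{n-c}B^{2c}=0$.
\item[(b)] The cup product
\[
H^0(X,\Omega^i)^G\otimes R^c\to H^{i+2c}(X)/B^{i+2c}
\]
is injective.
\end{itemize}
\end{prop}

\begin{proof}
We may work over $\C$. In degrees $<2g-2$, the intersection cohomology of the Satake compactification of $\sA_g$ is spanned by the classes in $R$ (Ta\"\i bi's appendix to \cite{HT}). By the decomposition theorem, it has the same image in $H^*(\sA_g)$ as $H^*(X)^G$. This gives the first assertion of (a).

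Let $D$ be a boundary divisor. Over $D$, the universal semi-abelian scheme is an extension by a torus of a generically abelian semi-abelian scheme of dimension $h<g$ (\cite{FC}, I.2 and IV). So there are a smooth alteration $\tilde D\to D$ and a morphism $f:\tilde D\to X'$ to a smooth toroidal compactification in genus $h$, such that the classes in $R$ on $\tilde D$ are pulled back from $X'$. As $\dim X'\le n-g$, the class $\lambda_1^{n-c}$ vanishes on $D$. This proves (a).

Next we claim that
\begin{equation}\label{bdry}
(\alpha\cdot y)|_D=0\qquad\text{for }\alpha\in H^0(X,\Omega^i)^G,\ y\in R^{n'-c}.
\end{equation}
We may assume that $D$ lies over the standard boundary component, so that $f$ is given by the upper left $h\times h$ block $\tau'$ of $\tau$. In the Fourier expansion $\alpha=\sum_{T\ge0} a(T)q^T$, only those $T$ which are supported in this block contribute to $\alpha|_D$. For such $T$, the vector $a(T)\in\rho$ is fixed by the unipotent radical of the stabilizer of $\C^h\subset\C^g$, since the integral points of this radical fix $T$. Hence $a(T)$ lies in the module generated by the highest weight vector under the Levi subgroup.

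If $h\ge r$, this module is spanned by the $\omega_U$ with $U\subset\C^h$. Each of them is divisible by the top exterior power of $U\cdot\C^h$, which has codimension $(h-r)(h-r+1)/2$ in the span of the $d\tau'_{ab}$. This codimension is at most $n'-(g-r)$, which is less than $n'-c$. If $h<r$, the module is spanned by the $\omega_U$ with $U\supset\C^h$, and these are divisible by all $d\tau'_{ab}$. In both cases $\alpha\wedge f^*\eta=0$ on $\tilde D$ for every form $\eta$ of type $(n'-c,n'-c)$ on $X'$. This proves \eqref{bdry}.

A class $z\in R^{n'}$ is represented on $X$, as a current, by an invariant form $\phi_z$ on $\mathfrak H_g$ (\cite{Mu1}). Evaluate it at the point $\sqrt{-1}\cdot 1_g$. By Schur's lemma for ${\rm U}(g)$, there is a constant $t(z)$ with
\[
a\wedge\bar b\wedge\phi_z=t(z)\langle a,b\rangle\,{\rm vol}\qquad\text{for } a,b\in\rho .
\]
Taking $a=b=\omega_U$ with $U=\C^r$ shows that $t(z)$ is given by the restriction of $\phi_z$ to $\{\sqrt{-1}\cdot1_r\}\times\mathfrak H_{g-r}$. By Hirzebruch proportionality, $t(z)=t_0\int_{LG_{g-r}}z$ with $t_0\ne0$ independent of $z$. So for $\alpha,\beta\in H^0(X,\Omega^i)^G$,
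\begin{equation}\label{prop}
\int_X\alpha\,\bar\beta\, z=t_0\,\langle\alpha,\beta\rangle_{L^2}\int_{LG_{g-r}}z .
\end{equation}

Now suppose that $\sum\alpha_jx_j\in B^{i+2c}$, with $\alpha_j$ orthonormal and $x_j\in R^c\otimes\C$. Multiply by $\bar\alpha_j y$, where $y\in R^{n'-c}$. By \eqref{bdry} and \eqref{prop}, $\int_{LG_{g-r}}x_jy=0$. Poincar\'e duality on $LG_{g-r}$ gives $x_j=0$. This proves (b).
\end{proof}

\begin{rmk}
The result quoted from \cite{HT} is obtained there from Arthur's classification, which is used nowhere else in this note. Borel's stability theorem \cite{Bo} can replace it if one restricts $c$ to a smaller range, still linear in $g$.
\end{rmk}

\subsection{Characteristic $p>0$}
Fix an isomorphism $\C\cong\overline{\Q}_p$ compatible with the valuation on $\Q(\zeta_N)\subset K$.

\begin{lem}\label{coeff}
Assume that all slopes of $H$ are $\le i-1$. Then the Fourier coefficients $a(T)$ of any $\alpha\in H^0(X_\C,\Omega^i)^G$ tend to $0$ $p$-adically as $T$ tends to $0$ $p$-adically.
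\end{lem}

\begin{proof}
By linearity we may assume that $\alpha$ is defined over $\Z[1/N,\zeta_N]$. By assumption, $p^{i-1}F^{-1}$ has bounded orbits on $H$. So there is an $e$ such that
\[
p^{e+(i-1)j}\alpha\in F^jH^i_{\rm cris}(X_k/W(k))\qquad\text{for all } j\ge0 .
\]
On an affine open set, $F$ is induced by a lifting of Frobenius, and such a lifting is divisible by $p^i$ on $i$-forms. Hence $p^{e+(i-1)j}\alpha$ is locally exact modulo $p^{ij}$.

The completion of $X_{W(k)}$ at a zero-dimensional boundary stratum has coordinates $t_1,\dots,t_n$ in which $q^T$ is the monomial whose exponents are the coordinates of $NT$ in a basis of the half-integral matrices. The expansion of $\alpha$ there is its Fourier expansion, up to a constant factor (\cite{FC}, IV and V.1). Write forms in terms of the $dt_a/t_a$. In an exact form, the coefficient of a monomial is divisible by the greatest common divisor of its exponents. So the coefficient of $q^T$ in $\alpha$ is divisible by $p^{j-e}$ as soon as $T$ is divisible by $p^{ij}$.
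\end{proof}

We turn this into a congruence for isometries. Let $(\mathbf V,b)$ be a positive definite rational quadratic space of dimension $2r$, with an even self-dual $\Z[1/p]$-lattice, and let $\mathbf\Gamma$ be the isometry group of that lattice. A {\it polarization} of $\mathbf V\otimes\Q_p$ is a decomposition $I^+\oplus I^-$ into totally isotropic subspaces. Fix a source polarization $I_1^\pm$ and a target polarization $I_2^\pm$. If the block $a(\gamma):I_1^+\to I_2^+$ of an isometry $\gamma$ is invertible, then there is a unique factorization
\begin{equation}\label{cell}
\gamma=\begin{pmatrix}1&0\\ y(\gamma)&1\end{pmatrix}
\begin{pmatrix}a(\gamma)&0\\0&a(\gamma)^{*-1}\end{pmatrix}
\begin{pmatrix}1&x(\gamma)\\0&1\end{pmatrix}
\end{equation}
with skew maps $x(\gamma):I_1^-\to I_1^+$ and $y(\gamma):I_2^+\to I_2^-$.

\begin{prop}\label{congr}
Assume that all slopes of $H$ are $\le i-1$. Let $\La_1\subset I_1^+$ and $\La_2\subset I_2^+$ be $\Z_p$-lattices with chosen bases. Let $\Omega_1$ and $\Omega_2$ be compact open sets of skew maps. Then for $j\gg0$
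\begin{equation}\label{sum}
\sum_\gamma\det\bigl(p^ja(\gamma)\bigr)^\nu\equiv0\pmod{p^\nu},
\end{equation}
where $\gamma$ runs over the elements of $\mathbf\Gamma$ with $p^ja(\gamma)\La_1=\La_2$, $x(\gamma)\in\Omega_1$ and $y(\gamma)\in\Omega_2$.
\end{prop}

\begin{proof}
For $t=1,2$ let $\La_t^\vee\subset I_t^-$ be the dual of $\La_t$. Let $L_t\subset\mathbf V$ be the even unimodular lattice which is $\La_t\oplus\La_t^\vee$ at $p$ and is the given lattice away from $p$. Let $u_1,\dots,u_r$ be the dual basis of $\La_2^\vee$. For $v=(v_1,\dots,v_g)\in L_2^g$ put $\xi_a(v)=\sum_l b(u_a,v_l)e_l$. Since the $u_a$ span an isotropic space,
\[
\sum_{v\in L_2^g}\bigl(\xi_1(v)\wedge\dots\wedge\xi_r(v)\bigr)^{\otimes\nu}\exp\Bigl(\pi\sqrt{-1}\sum_{l,l'}b(v_l,v_{l'})\tau_{ll'}\Bigr)
\]
is a theta series with pluriharmonic coefficients. It is a modular form for ${\rm Sp}_{2g}(\Z)$ of weight $(\nu,\dots,\nu,0,\dots,0)\otimes\det^r\cong\rho$ (\cite{Fr}).

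As $g\ge2r$, there is a surjection $\Z^g\to L_1$. Consider the Fourier coefficient indexed by $p^{2j}$ times its Gram matrix. The $v$ which contribute correspond to the $\gamma\in\mathbf\Gamma$ with $p^j\gamma L_1\subset L_2$. Evaluating the coefficient on a lift of the basis of $\La_1$ gives $\sum\det(p^ja(\gamma))^\nu$, summed over these $\gamma$. By Lemma \ref{coeff} this tends to $0$.

The terms with $p^ja(\gamma)\La_1\ne\La_2$ are divisible by $p^\nu$. If $p^ja(\gamma)\La_1=\La_2$, then by \eqref{cell} the condition $p^j\gamma L_1\subset L_2$ says that $x(\gamma)\La_1^\vee\subset\La_1$ and $y(\gamma)\La_2\subset\La_2^\vee$. This proves \eqref{sum} for two particular lattices $\Omega_1^0,\Omega_2^0$ of skew maps.

Replacing $(\La_1,\La_2,j)$ by $(p^l\La_1,p^{-l}\La_2,j-2l)$ proves it for $p^{2l}\Omega_1^0$ and $p^{2l}\Omega_2^0$. Replacing $I_1^-$ and $I_2^+$ by graphs of skew maps translates $x(\gamma)$ and $y(\gamma)$, and does not change the matrix of $a(\gamma)$. So \eqref{sum} holds for all cosets of these lattices. Finally, each $\Omega_t$ is a finite disjoint union of such cosets.
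\end{proof}

\section{Hermitian lattices}\label{sec3}
We prove Proposition \ref{slope} by exhibiting a space $\mathbf V$ for which \eqref{sum} fails.

\subsection{A graph of lattices}
If $p$ is odd, let $\D=\Q(\zeta_p)$, $\sO=\Z[\zeta_p]$, $\varpi=\zeta_p-\zeta_p^{-1}$ and $P=\langle\zeta_p\rangle$. If $p=2$, let $\D$ be the rational Hamilton quaternions, $\sO$ the Hurwitz order, $\varpi=1+\mathbf i$, and $P$ the quaternion group of order $8$. Put $d=\dim_\Q\D$ and $\mu=\{z\in\sO: z\bar z=1\}$.

In both cases $\varpi\sO$ is the only prime above $p$, and its residue field $\kappa$ is $\F_p$ or $\F_4$. The group $P$ spans $\D$, is trivial modulo $\varpi$, and is normal of index prime to $p$ in $\mu$. The ring $\sO$ has a $\Z$-basis in $\mu$.

Let $m$ be even. On $V=\D^{2m}$ consider the Hermitian form $h(v,w)=\sum v_a\bar w_a$ and its reduced trace $b$ down to $\Q$. The lattice $\sO[1/p]^{2m}$ is even and self-dual for $b$. Let $\Gamma$ be the group of its $b$-isometries which normalize $P$. They are semilinear over $\sO$, and $\mu\subset\Gamma$. By a {\it lattice} we now mean an $\sO$-lattice $L\subset V$ with $L[1/p]=\sO[1/p]^{2m}$. We identify it with its completion at $p$ when convenient.

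An {\it edge} is a pair of lattices $L'\subset L$ with $L^\vee=L$ and $L'^\vee=\varpi^{-1}L'$. We call $L$ and $L'$ {\it vertices} of type $0$ and type $1$. Edges exist, because $h$ is hyperbolic at $p$ for $m$ even.

The values of $h$ on a vertex $L$ generate an ideal $\mathfrak a$. It is the inverse different for type $0$, and $\varpi$ times the inverse different for type $1$. Modulo $\varpi\mathfrak a$, the form $h$ induces a nondegenerate split form on $L/\varpi L$. This form is symplectic for type $0$. For type $1$ it is orthogonal if $p$ is odd, and Hermitian if $p=2$. The edges through a vertex correspond to the Lagrangians, that is the $m$-dimensional isotropic subspaces, of this residue space. The edge $(L,L')$ corresponds to $L'/\varpi L$ at $L$, and to $\varpi L/\varpi L'$ at $L'$.

\begin{lem}\label{lift}
Let $L$ be a vertex, completed at $p$. Every Lagrangian of $L/\varpi L$ lifts to an isotropic direct summand $\La^+$ of $L$, and every such summand has an isotropic complement $\La^-$. Every Lagrangian complement to $\La^-/\varpi\La^-$ is the reduction of the graph of an $\sO$-linear skew map $\La^+\to\La^-$.
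\end{lem}

\begin{proof}
There is a $\theta\in\sO\otimes\Z_p$ with $\theta+\bar\theta=1$. So a Hermitian matrix with entries in an ideal can be written $M+\bar M^t$, where $M$ has entries in the same ideal. Lift a basis of the Lagrangian. If the Gram matrix of the lifts lies in $\varpi^s\mathfrak a$ with $s\ge1$, we can therefore correct them by elements of $\varpi^sL$ so that it lies in $\varpi^{2s}\mathfrak a$. In the limit we get $\La^+$. Correcting a dual family by elements of $\La^+$ gives $\La^-$ in one step. The same correction makes an arbitrary lift of a skew map skew.
\end{proof}

In particular, the unitary group at $p$ is transitive on the decompositions $L=\La^+\oplus\La^-$ of vertices of a given type.

\subsection{Automorphisms}
There are finitely many $\Gamma$-orbits of vertices. Indeed, there are finitely many positive definite integral lattices of given rank and determinant, and each has a finite isometry group. We give the orbit of a vertex or edge with stabilizer $S$ the {\it mass} $1/[S:\mu]$.

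\begin{prop}\label{rare}
Among the vertices of either type, the proportion of the mass carried by those with stabilizer $\ne\mu$ tends to $0$ as $m\to\infty$.
\end{prop}

In the proof, implied constants depend only on $p$. Fix a power $Q\ge4dp$ of $p$ and put $A=\sO/Q^2\sO$. Call a vertex {\it short} if it contains a vector $v\ne0$ with $b(v,v)\le m^{4/5}$.

\begin{lem}\label{index}
Let $m$ be large, and let $L$ be a vertex which is not short. Let $\gamma\in\Gamma\setminus\mu$ satisfy $Q^2\gamma L\subset L$, and let $z\in\sO$. Then the kernel $L_0$ of $\gamma-z:L\to V/Q^2L$ has index at least $2^{m^{3/4}}$.
\end{lem}

\begin{proof}
By the pigeonhole principle there are $a,a'\in\sO$, not both zero, with coordinates in $[-Q,Q]$ and $az\equiv a'$ modulo $Q^2$. The map $\delta=a\gamma-a'$ has operator norm at most $2dQ$, and $\delta L_0\subset Q^2L$. It is not zero, since $\Gamma\cap\D=\mu$. Let $u$ be its rank over $\Q$.

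The orthogonal projection of $L$ to $(\ker\delta)^\perp$ is dual to $L^\vee\cap(\ker\delta)^\perp$. Since $b(L^\vee,L^\vee)\subset p^{-1}\Z$, this projection has covolume at most $p^{u/2}$. So $Q^2\delta L\subset L$ has covolume $2^{O(u)}$. By Minkowski's theorem it contains a vector $v\ne 0$ with $b(v,v)=O(u)$. As $L$ is not short, $u\ge m^{3/4}$.

The integral lattice $Q^{-2}\delta L_0\subset L$ has covolume at least $1$. Its covolume is also at most $(2p)^{-u}p^{u/2}[L:L_0]$. Hence $[L:L_0]\ge2^u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rare}]
We use two counting facts. The first is that a positive definite integral lattice of rank $l$ has at most $(l+1)^{2t}$ vectors $v$ with $b(v,v)=t$. Indeed, the polynomials $\prod_{a=-t}^{t-1}(b(v,\cdot)-a)$ attached to them have degree $2t$, and evaluation at these vectors shows that they are linearly independent.

For the second, call {\it neighbours} of a vertex $L$ the vertices $\tilde L=Q^{-1}\La+QL$, where $\La$ is an isotropic summand of rank $m$. This relation is symmetric and preserves types. The neighbours correspond bijectively to the images $\bar\La\subset L/Q^2L$. We claim that if an $\sO$-module $U\subset L/Q^2L$ is generated by $t\le m$ elements, then
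\begin{equation}\label{prob}
\text{the proportion of neighbours with $\bar\La\supset U$ is at most }|U|^{t-m}.
\end{equation}
All $\bar\La$ have the same number of complements of the same kind. So by double counting it suffices to bound the proportion among the graphs of skew maps $y:\La^+\to\La^-$, for a fixed decomposition of $L$. If some graph contains $U$, then $U$ projects isomorphically onto a submodule $U_0\subset\La^+/Q^2\La^+$, and $y|_{U_0}$ is prescribed. Choose a basis of $\La^+$ such that $U_0$ lies in the span of the first $t$ vectors, and take the dual basis of $\La^-$. The lower left $(m-t)\times t$ block of $y$ is arbitrary. Its restriction to $U_0$ is therefore equidistributed in ${\rm Hom}(U_0,A^{m-t})$, which has $|U|^{m-t}$ elements. This proves \eqref{prob}.

Now choose $L$ at random according to mass, and choose a neighbour $\tilde L$ uniformly. The orbit of the pair $(L,\tilde L)$ occurs with probability inversely proportional to the order of its stabilizer. So its distribution is symmetric in $L$ and $\tilde L$.

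{\it Short vertices are rare.} By symmetry, the probability that $\tilde L$ is short is at most twice the probability that it is short and that its minimum does not exceed that of $L$. In that case let $v$ be a minimal vector of $\tilde L$. Then $Qv$ lies in $L\setminus Q^2L$, and its image lies in $\bar\La$. For given $L$ there are $2^{o(m)}$ possibilities for $Qv$. By \eqref{prob}, each lies in $\bar\La$ with probability at most $2^{1-m}$. So the probability that $\tilde L$ is short tends to $0$, and the same holds for $L$.

{\it Automorphisms are rare.} Fix $L$ not short. If $\gamma\in\Gamma$ fixes a neighbour of $L$, then $Q^2\gamma\in{\rm End}_\Z(L)$. The form $p\,{\rm tr}(f^*f')$ on ${\rm End}_\Z(L)$ is integral, and its value on $Q^2\gamma$ is $O(m)$. So there are $2^{O(m\log m)}$ such $\gamma$. Fix one of them outside $\mu$, and let $\pi$ be the proportion of neighbours which it fixes. It suffices to show that $\pi\le2^{-\epsilon m^{5/4}}$ for some $\epsilon>0$ depending only on $p$.

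Let $s=\lfloor\sqrt m\rfloor$, and let $v_1,\dots,v_s$ be Haar random vectors in the completion of $L$. Let $U_a\subset Q^{-2}L/Q^2L$ be the $\sO$-module generated by $v_1,\gamma v_1,\dots,v_a,\gamma v_a$. For each neighbour $\tilde L$, with probability at least $|A|^{-ms}/2$ the $v_a$ lie in $Q\tilde L$ and are independent modulo $\varpi L$. If moreover $\gamma$ fixes $\tilde L$, then $U_s\subset\bar\La$. For independent $v_a$ we have $|U_s|=|A|^sJ$ with $J\ge1$. So \eqref{prob} gives
\begin{equation}\label{pi}
\pi\le 2|A|^{2s^2}\int_{\text{independent}}J^{2s-m}.
\end{equation}

Call the index $a$ bad if $|U_a|<2|A||U_{a-1}|$. For a bad index, either $zv_a\in U_{a-1}$ for some $z\ne0$ in $A$, or $(\gamma-z)v_a\in U_{a-1}$ for some $z\in A$. By Lemma \ref{index}, given $v_1,\dots,v_{a-1}$, this has probability at most $2^{O(s)-m^{3/4}}$.

Choose $\eta>0$ with $(2|A|)^\eta\le\sqrt2$. If at most $\eta s$ indices are bad, then $J\ge2^{s/2}$. More than $\eta s$ indices are bad with probability at most $2^{O(m)-\eta sm^{3/4}}$. Thus \eqref{pi} gives
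\[
\pi\le2^{O(m)}\bigl(2^{-s(m-2s)/2}+2^{-\eta sm^{3/4}}\bigr),
\]
which is the required bound.
\end{proof}

\subsection{Harmonic functions}
We recall two facts about the spherical building of a finite classical group in characteristic $p$. The {\it Steinberg module} consists of the $\F_p$-valued functions on chambers whose sum over every panel is zero.

First, its dimension is the order of a Sylow $p$-subgroup (the Solomon--Tits theorem \cite{So}).

Second, the operator which sums over the chambers in a given relative position $w$ acts on it by $(-1)^{l(w)}$. For a simple reflection this is the definition, and the general case follows from a reduced expression for $w$.

A {\it chamber} of our graph is an edge $(L,L')$ with a complete flag in $L'/\varpi L$. By taking annihilators, this is the same as a complete flag in $\varpi L/\varpi L'$. So the chambers through a vertex are the complete isotropic flags of its residue space. They form the spherical building of that space, or two copies of it in the orthogonal case, one for each family of Lagrangians. A function on chambers is {\it harmonic} if its restriction to each of these buildings lies in the Steinberg module. Then its restriction to the flags over any edge lies in the Steinberg module of ${\rm GL}_m(\kappa)$.

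\begin{prop}\label{harm}
For $m$ large there are two linearly independent $\Gamma$-invariant harmonic functions supported over edges with stabilizer $\mu$.
\end{prop}

\begin{proof}
Let $M$ be the total mass of the edges. Let $n_t$ be the number of edges through a vertex of type $t$, so that these vertices have total mass $M/n_t$. Call a vertex good if its stabilizer is $\mu$, and an edge good if both its vertices are. By Proposition \ref{rare}, for $m$ large there are at least $0.95M$ orbits of good edges, and $M\ge n_0\ge40$.

Let $s_0$ be the dimension of the Steinberg module of ${\rm GL}_m(\kappa)$. Consider the invariant functions supported over good edges which lie in this module over each edge. As $\mu$ fixes all chambers, they form a space of dimension at least $0.95Ms_0$.

These functions vanish at the vertices which are not good. At a good vertex of type $t$, harmonicity imposes at most $(1-f_t)n_ts_0$ conditions, where $f_tn_ts_0$ is the dimension of the space of harmonic functions at that vertex. The formula for the number of Lagrangians gives for $f_t^{-1}$ the values
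\[
\prod_{a=1}^m(1+|\kappa|^{-a}),\qquad\prod_{a=1}^{m-1}(1+p^{-a}),\qquad\prod_{a=1}^m(1+2^{1-2a})
\]
in the symplectic, orthogonal and Hermitian cases. The first two are at most $e^{1/2}$, since $|\kappa|\ge3$ and $p$ is odd in the orthogonal case. The third is at most $\frac32e^{1/6}$. So $f_t>0.55$. There are thus at most $0.9Ms_0$ conditions in all, and the solutions form a space of dimension at least $M/20\ge2$.
\end{proof}

Let $\sE$ be a set of representatives for the orbits of edges with stabilizer $\mu$. By Lemma \ref{lift} we can write each $e\in\sE$ as
\[
e=(\La_e^+\oplus\La_e^-,\ \La_e^+\oplus\varpi\La_e^-).
\]
This gives a polarization of $V\otimes\Q_p$. Put $E_e=\La_e^+/\varpi\La_e^+$. Let $C$ be the $\F_p$-vector space with basis the complete flags of the spaces $E_e$, $e\in\sE$. We view the functions of Proposition \ref{harm} as elements of $C$.

For $e,f\in\sE$, use \eqref{cell} with source $f$ and target $e$. Let $\Gamma_j(e,f)$ be the finite set of $\gamma\in\Gamma$ with
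\[
p^ja(\gamma)\La_f^+=\La_e^+,\qquad x(\gamma)\La_f^-\subset\La_f^+,\qquad y(\gamma)\La_e^+\subset\varpi\La_e^- .
\]
For such $\gamma$, the map $p^ja(\gamma)$ induces a semilinear bijection $\bar\gamma:E_f\to E_e$. Define $T_j:C\to C$ on a flag $\Phi$ of $E_f$ by
\[
T_j\Phi=\sum_{e\in\sE}\ \sum_{\gamma\in\Gamma_j(e,f)/\mu}\bar\gamma\Phi .
\]

\begin{lem}\label{eigen}
The functions $c$ of Proposition \ref{harm} satisfy $T_jc=\pm c$.
\end{lem}

\begin{proof}
A {\it step} at a vertex replaces the Lagrangian of a chamber by a complementary one, and its flag by the annihilator flag in the complement. The chambers reached in one step are those in a fixed relative position. In the orthogonal case they lie in the same building, as $m$ is even. So summing over one step multiplies $c$ by a sign which depends only on the type.

Start from a chamber $(e,\Phi)$ and take $2s$ steps, alternately at the vertices of type $1$ and of type $0$. Put
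\[
e_s=(\varpi^{-s}\La_e^+\oplus\varpi^s\La_e^-,\ \varpi^{-s}\La_e^+\oplus\varpi^{s+1}\La_e^-).
\]
By Lemma \ref{lift}, the choices in the $l$-th step correspond to the $\sO$-linear skew maps $\La_e^+\to\varpi^l\La_e^-$ modulo those with values in $\varpi^{l+1}\La_e^-$. So the chambers reached are the images of $(e_s,\varpi^{-s}\Phi)$ under the matrices $\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$, each reached once. Here $y$ runs over the $\sO$-linear skew maps $\La_e^+\to\varpi\La_e^-$ modulo those with values in $\varpi^{2s+1}\La_e^-$.

Choose $s$ with $\varpi^s\sO=p^j\sO$. By \eqref{cell}, an edge $\gamma f$ is reached if and only if $\gamma\in\Gamma_j(e,f)$. The chamber reached over it is then $\gamma(f,\bar\gamma^{-1}\Phi)$. Every edge in the support of $c$ is $\gamma f$ for a unique $f\in\sE$ and a unique coset $\gamma\mu$. So the sum of $c$ over the chambers reached is $(T_jc)(e,\Phi)$.
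\end{proof}

\subsection{Gluing two lattices}
Proposition \ref{congr} only counts isometries, whereas $T_j$ records their action on flags. We recover that action by gluing two copies of $V$.

\begin{proof}[Proof of Proposition \ref{slope}]
Fix $m\ge4$ as in Proposition \ref{harm}, and put $r=2md$. Let $\mathbf V=V\oplus V$, which has dimension $2r$, and let $\mathbf P=P\times P\subset\mathbf\Gamma$. Suppose that for some $g\ge2r$ all slopes of $H$ are $\le i-1$.

Let $e_1,e_2,f_1,f_2\in\sE$, and let $\psi:E_{f_1}\to E_{f_2}$ and $\varphi:E_{e_1}\to E_{e_2}$ be semilinear bijections. We apply Proposition \ref{congr} to the following data.
\begin{itemize}
\item The source polarization comes from $(f_1,f_2)$, and the target polarization from $(e_1,e_2)$.
\item $\La_1\subset\La_{f_1}^+\oplus\La_{f_2}^+$ is the inverse image of the graph of $\psi$, and $\La_2\subset\La_{e_1}^+\oplus\La_{e_2}^+$ is the inverse image of the graph of $\varphi$.
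\item $\Omega_1$ consists of the $\Z_p$-linear skew maps $\La_{f_1}^-\oplus\La_{f_2}^-\to\La_{f_1}^+\oplus\La_{f_2}^+$, and $\Omega_2$ of those $\La_{e_1}^+\oplus\La_{e_2}^+\to\varpi\La_{e_1}^-\oplus\varpi\La_{e_2}^-$.
\end{itemize}
There are finitely many such choices, so we can fix one $j$ for which \eqref{sum} holds for all of them.

These data are stable under $\mathbf P$, since $P$ is trivial modulo $\varpi$. The elements of $\mathbf P$ have determinant $1$ on $\La_1$ and $\La_2$. So the sum \eqref{sum} runs over a union of double cosets $\mathbf P\gamma\mathbf P$, and the summand is constant on each. A double coset has $|\mathbf P|$ elements if $\gamma$ normalizes $\mathbf P$. Otherwise its cardinality is divisible by $p|\mathbf P|$. Since $p|\mathbf P|$ divides $p^7$ and $\nu\ge7$, the sum over the normalizing $\gamma$, taken modulo $\mathbf P$, vanishes modulo $p$.

An element which normalizes $\mathbf P$ permutes the two copies of $V$, since these are the isotypic components. So the elements in question are the pairs in $\Gamma_j(e_1,f_1)\times\Gamma_j(e_2,f_2)$, and the pairs in $\Gamma_j(e_2,f_1)\times\Gamma_j(e_1,f_2)$ followed by the exchange of factors, which carry the graph of $\psi$ to the graph of $\varphi$.

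Their summands are all congruent to the same unit modulo $p$. This is clear for $p=2$. For $p$ odd, compute $\Z_p$-determinants in bases induced by $\sO$-bases. A semilinear bijection has determinant $(\pm1)^m=1$ times the norm of a unit of $\Z_p[\zeta_p]$, and such a norm is $1$ modulo $p$. The exchange of factors has determinant $1$. We conclude that
\begin{equation}\label{count}
\text{the number of these pairs modulo $\mathbf P$ is divisible by }p.
\end{equation}

Put $\Delta_\varphi=\sum_\Phi\Phi\otimes\varphi\Phi\in C\otimes C$, and let $\iota$ exchange the factors of $C\otimes C$. Multiply the number in \eqref{count} by $\Delta_\varphi$, and sum over $e_1$, $e_2$ and $\varphi$. As $[\mu:P]$ is prime to $p$, we obtain
\begin{equation}\label{kill}
(1+\iota)(T_j\otimes T_j)\Delta_\psi=0\qquad\text{for all }f_1,f_2,\psi .
\end{equation}

For a flag $\Phi_0$ of $E_{f_1}$, let $S(\Phi_0)\in C$ be the sum of the flags opposite to it, and let $U$ be the unipotent radical of its stabilizer. The sum $\sum_{u\in U}u\Phi$ equals $S(\Phi_0)$ if $\Phi$ is opposite to $\Phi_0$. Otherwise it is zero, because the stabilizer of $\Phi$ in $U$ is a nontrivial $p$-group. Hence
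\[
\sum_{u\in U}\Delta_{\psi u}=S(\Phi_0)\otimes S(\psi\Phi_0).
\]
Here $\psi\Phi_0$ can be any flag of $E_{f_2}$.

A harmonic $c\in C$ satisfies $c=\pm\sum_\Phi c(\Phi)S(\Phi)$, by the second fact above applied to the longest element for ${\rm GL}_m$. So for the functions $c_1,c_2$ of Proposition \ref{harm}, the tensor $c_1\otimes c_2$ is a linear combination of the $\Delta_\psi$. Now \eqref{kill} and Lemma \ref{eigen} give $c_1\otimes c_2+c_2\otimes c_1=0$. This contradicts the linear independence of $c_1$ and $c_2$.
\end{proof}

\section{Chow groups and alterations}\label{sec4}
\subsection{The cohomology which survives on a subvariety}
The quotient $X_k/G$ is a projective compactification of $\sA_g\otimes k$. For $Z\subset\sA_g\otimes k$ irreducible, let $Z'\subset X_k$ be the closure of its reduced inverse image. Each component of $Z'$ has a smooth projective alteration \cite{dJ}. The next statement adapts \cite{BE}, Proposition 1.2, and with it Bloch's argument \cite{Bl}, to the quotient by $G$.

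\begin{prop}\label{diag}
Assume that there is a dominant rational map $Y_0\times\P^s\dashrightarrow Z$ with $\dim Y_0<i$. Let $\sigma:Y\to X_k$ be a smooth projective alteration of a component of $Z'$. Then all slopes of $\sigma^*H$ are $\le i-1$.
\end{prop}

\begin{proof}
Choose $u\in\P^s(k)$ such that the map is defined at the generic point of $Y_0\times\{u\}$. Let $Z_0\subset X_k/G$ be the closure of the image of $Y_0\times\{u\}$, and let $Z_0'\subset X_k$ be its inverse image. Then $\dim Z_0'<i$.

Let $\eta\in X(k(Y))$ be the point defined by $\sigma$. Over a large algebraically closed field, its image in $X_k/G$ comes from a generic point $(y,u')$ of $Y_0\times\P^s$. Joining $u'$ to $u$ by a line shows that this image is rationally equivalent to a point of $Z_0$. Now $CH_0(X_k/G)_\Q=CH_0(X_k)_\Q^G$, and the same holds after any field extension (\cite{Fu}, Example 1.7.6). So over the large field the class of $\sum_{\gamma\in G}\gamma\eta$ vanishes in $CH_0(X_k\setminus Z_0')_\Q$. The kernel of base change on Chow groups is torsion, so it vanishes over $k(Y)$.

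Spreading out over $Y$, we get
\[
\sum_{\gamma\in G}{\rm graph}(\gamma\sigma)=\Xi_1+\Xi_2\qquad\text{in }CH_{\dim Y}(Y\times X_k)_\Q .
\]
Here $\Xi_1$ is supported on $Y\times Z_0'$, and $\Xi_2$ on $Y_1\times X_k$ for a divisor $Y_1\subset Y$. The left side acts on $H$ as $|G|\sigma^*$.

Let $\tilde Z_0$ and $\tilde Y_1$ be smooth projective alterations of $Z_0'$ and $Y_1$. The action of $\Xi_1$ factors through $H^i(\tilde Z_0)$, whose slopes are at most $\dim\tilde Z_0\le i-1$. The action of $\Xi_2$ factors through $H^{i-2}(\tilde Y_1)(-1)$, whose slopes lie in $[1,i-1]$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r$ from Proposition \ref{slope}, and let $c<g-r$ be the codimension of $Z$. The cycle class of $Z'$ is $G$-invariant. By Proposition \ref{cup}(a),
\[
[Z']\equiv x\pmod{B^{2c}}\qquad\text{for some } x\in R^c\otimes K .
\]
The class $\lambda_1$ comes from an ample class on the minimal compactification (\cite{FC}, V.2), so $[Z']\cdot\lambda_1^{n-c}>0$. As $\lambda_1^{n-c}B^{2c}=0$, it follows that $x\ne0$.

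The cohomology groups of $X$ and of its boundary divisors are admissible filtered $\varphi$-modules \cite{Fa}, and such modules form an abelian category. Give $R^c\otimes K$ slope $c$ and Hodge weight $c$. Then the kernel $M$ of the cup product
\[
H\otimes R^c\to H^{i+2c}(X_K)/B^{i+2c}
\]
is admissible. Proposition \ref{cup}(b) says that ${\rm Fil}^{i+c}M=0$. The Newton polygon of $M$ lies above its Hodge polygon and has the same endpoints. So all slopes of $M$ are $\le i+c-1$.

By Proposition \ref{slope} there is a nonzero $a$ in the part of $H$ of slopes $>i-1$. Then $a\otimes x\notin M$. Since $B^*$ is an ideal, we obtain
\begin{equation}\label{nonzero}
a\cdot[Z']\ne0 .
\end{equation}
Suppose that $Y_0\times\P^s$ dominates $Z$, with $\dim Y_0<i$. By Proposition \ref{diag}, $\sigma^*a=0$ for an alteration $\sigma$ of each component of $Z'$. By the projection formula,
\[
a\cdot[Z']=\sum_\sigma(\deg\sigma)^{-1}\sigma_*\sigma^*a=0 ,
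\]
which contradicts \eqref{nonzero}.
\end{proof}

\subsection{Example}
Let $V_f\subset\sA_g\otimes k$ be the locus of abelian varieties of $p$-rank at most $f$. It has pure codimension $g-f$ \cite{NO}. By Theorem \ref{main}, no component of $V_f$ is unirational if $g\ge2r$ and $f>r$. For $f<g$ these loci contain no ordinary point. The theorem also applies to every divisor in $\sA_g\otimes k$, and to every component of a Newton or Ekedahl--Oort stratum of codimension $<g-r$.

Some bound on the codimension is necessary, since the hyperelliptic Jacobians form a unirational subvariety of dimension $2g-1$. Our argument does not determine the largest dimension of a unirational subvariety.

\begin{thebibliography}{99}
\bibitem{Ba} Bannai, E.: Positive definite unimodular lattices with trivial automorphism groups, Mem. Amer. Math. Soc. {\bf 85} (1990), no. 429.
\bibitem{BE} Blickle, M., Esnault, H.: Rational singularities and rational points, arXiv preprint, January 2006.
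\bibitem{Bl} Bloch, S.: Lectures on algebraic cycles, Duke University Mathematics Series IV (1980).
\bibitem{Bo} Borel, A.: Stable real cohomology of arithmetic groups, Ann. Sci. \'Ecole Norm. Sup. {\bf 7} (1974), 235--272.
\bibitem{dJ} de Jong, A. J.: Smoothness, semi-stability and alterations, Publ. Math. IHES {\bf 83} (1996), 51--93.
\bibitem{Ek} Ekedahl, T.: Sur le groupe fondamental d'une vari\'et\'e unirationnelle, C. R. Acad. Sci. Paris {\bf 297} (1983), 627--629.
\bibitem{Es} Esnault, H.: Varieties over a finite field with trivial Chow group of 0-cycles have a rational point, Invent. math. {\bf 151} (2003), 187--191.
\bibitem{Fa} Faltings, G.: Crystalline cohomology and $p$-adic Galois-representations, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press (1989), 25--80.
\bibitem{FC} Faltings, G., Chai, C.-L.: Degeneration of abelian varieties, Springer (1990).
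\bibitem{Fr} Freitag, E.: Thetareihen mit harmonischen Koeffizienten zur Siegelschen Modulgruppe, Math. Ann. {\bf 254} (1980), 27--51.
\bibitem{Fu} Fulton, W.: Intersection theory, Springer (1984).
\bibitem{vdG} van der Geer, G.: Siegel modular forms and their applications, in: The 1-2-3 of modular forms, Springer (2008), 181--245.
\bibitem{HT} Hulek, K., Tommasi, O.: The topology of $\sA_g$ and its compactifications, with an appendix by O. Ta\"\i bi, in: Geometry of moduli, Abel Symposia {\bf 14}, Springer (2018), 135--193.
\bibitem{Ka} Katz, N.: Internal reconstruction of unit-root $F$-crystals via expansion-coefficients, Ann. Sci. \'Ecole Norm. Sup. {\bf 18} (1985), 245--285.
\bibitem{Mu1} Mumford, D.: Hirzebruch's proportionality theorem in the non-compact case, Invent. math. {\bf 42} (1977), 239--272.
\bibitem{Mu2} Mumford, D.: On the Kodaira dimension of the Siegel modular variety, Lecture Notes in Math. {\bf 997}, Springer (1983), 348--375.
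\bibitem{NO} Norman, P., Oort, F.: Moduli of abelian varieties, Ann. of Math. {\bf 112} (1980), 413--439.
\bibitem{Sa} Sawin, W.: $\overline M_{1,n}$ is usually not uniruled in characteristic $p$, \'Epijournal G\'eom. Alg\'ebrique {\bf 3} (2019), Art. 3.
\bibitem{Sh} Shioda, T.: An example of unirational surfaces in characteristic $p$, Math. Ann. {\bf 211} (1974), 233--236.
\bibitem{So} Solomon, L.: The Steinberg character of a finite group with $BN$-pair, in: Theory of finite groups, Benjamin (1969), 213--221.
\bibitem{TV} Treumann, D., Venkatesh, A.: Functoriality, Smith theory, and the Brauer homomorphism, Ann. of Math. {\bf 183} (2016), 177--228.
\bibitem{Ve} Venkataramana, T. N.: Cohomology of compact locally symmetric spaces, Compositio Math. {\bf 125} (2001), 221--253.
\bibitem{We1} Weissauer, R.: Vektorwertige Siegelsche Modulformen kleinen Gewichtes, J. reine angew. Math. {\bf 343} (1983), 184--202.
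\bibitem{We2} Weissauer, R.: Untervariet\"aten der Siegelschen Modulmannigfaltigkeiten von allgemeinem Typ, Math. Ann. {\bf 275} (1986), 207--220.
\end{thebibliography}

\end{document}
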